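\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Bbf}{\mathbf B}
\newcommand{\Cbf}{\mathbf C}
\newcommand{\Dbf}{\mathbf D}
\newcommand{\Ebf}{\mathbf E}
\newcommand{\Gbf}{\mathbf G}
\newcommand{\Hbf}{\mathbf H}
\newcommand{\Ibf}{\mathbf I}
\newcommand{\Tbf}{\mathbf T}
\newcommand{\Dcal}{\mathcal D}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\Qcal}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
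\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Dir}{Dir}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Free boundaries near edges and vertices]{Structure of area-minimizing surfaces with free boundary near edges and vertices of the support}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a finiteness theorem for Courant's free boundary problem when the supporting surface in $\R^3$ is only piecewise real analytic. Precisely, the free trace of a minimizer is a locally finite union of points and analytic arcs, and each arc lies in a single face or in a single edge. This extends Lewy's theorem of 1951 to supports with edges and vertices, and appears to be new already for polyhedra. Along the way we show, in arbitrary codimension, that a minimizer on a curved polyhedron has a unique tangent map at every free boundary point, with a power rate of convergence.
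\end{abstract}

\maketitle

\section{Introduction}

In this article we study the boundary behavior of area-minimizing parametric surfaces whose boundary is free to move on a given set $S\subset\R^n$, called the \emph{support}. Such a surface is a conformal map of a bordered Riemann surface which minimizes the Dirichlet energy, and the image of the free part of the boundary is its \emph{trace}; see \cite{Co,DHT} for background. In the oldest examples, which go back to Gergonne and Schwarz, the support is made of pieces of planes. Schwarz's method presupposes that the solution is bounded by a finite chain of straight segments and planar arcs. The direct method gives no such information: a priori, the trace could reach an edge of $S$ and leave it again infinitely many times.

The existence theory is due to Courant \cite{Co}. Lewy \cite{Le2} proved that the trace is analytic when $S$ is a regular real analytic surface without boundary. For supports which merely satisfy a chord-arc condition, minimizers are H\"older continuous up to the boundary; see \cite{GH} and \cite[Chapter 2]{DHT}. Between these two extremes, the results closest to ours are the following.
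\begin{itemize}
\item[(1)] Near a \emph{single edge} there is a regularity theory. Hildebrandt and Nitsche \cite{HN} treated smooth supports with smooth boundary (see also \cite{Mu}). Hildebrandt and Sauvigny \cite{HS1,HS2} obtained asymptotic expansions in a wedge and described \emph{edge-creeping}, in which the trace follows the edge for a whole interval. Turowski \cite{Tu} studied this phenomenon on polygonal cylinders.
\item[(2)] For the \emph{scalar} thin obstacle problem in the plane, with analytic data, the contact set has locally finitely many components. This goes back to Lewy \cite{Le3}; nonlinear versions are due to Athanasopoulos \cite{At}, De Philippis, Spolaor and Velichkov \cite{DPSV}, and Ferreri, Spolaor and Velichkov \cite{FSV}.
\end{itemize}
For convex containers we also mention the $\eps$-regularity theorem of Edelen and Li \cite{EL} and the vertex-skipping theorem of Leonardi and Vianello \cite{LV}. The results in (2) are relevant where the surface is already known to be a $C^1$ graph near one edge. They do not apply at a vertex, where the surface may have a corner whose two sides see different parts of $S$. To our knowledge, it has remained open whether the trace on a general polyhedron, let alone on a piecewise analytic surface, consists of finitely many arcs. Here we answer this question affirmatively.

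\begin{definition}\label{d:support}
A closed set $S\subset\R^n$ is \emph{locally polyhedral} if each $p\in S$ has a neighborhood on which there is a $C^{1,1}$ diffeomorphism $\Psi$, with $\Psi(p)=0$ and $D\Psi(p)=\mathrm{Id}$, that carries $S$ onto a neighborhood of $0$ in a finite union $\Cbf$ of convex polyhedral cones.

For $n=3$, we call $S$ \emph{piecewise analytic} if in addition the following can be arranged at each $p$. The set $\Cbf\setminus\{0\}$ is a finite disjoint union of open half-lines and open planar sectors, each sector being bounded by two of the half-lines. Their preimages under $\Psi$, called the \emph{edges} and \emph{faces} at $p$, satisfy:
\begin{itemize}
\item[(a)] each edge (resp.\ face) lies in an embedded real analytic curve (resp.\ surface) through $p$;
\item[(b)] two faces which are tangent along a common edge lie in the same analytic surface.
\end{itemize}
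\end{definition}

One may insert artificial edges, so $p$ need not be a true vertex. Every two-dimensional polyhedral complex in $\R^3$ is piecewise analytic, with no restriction on its angles or on the number of faces along an edge. So is every set which is locally analytically diffeomorphic to such a complex, for example an analytic surface with analytic boundary, or the boundary of a transversal intersection or union of analytic domains.

Our results are local. We write $B_r^+(x_0)$ for the open upper half-disc in $\C$ centered at $x_0\in\R$, $I_r(x_0)$ for its open diameter and $\Gamma_r(x_0)$ for its semicircle, omitting $x_0$ when it is $0$.

\begin{assumption}\label{a:main}
The set $S\subset\R^n$ is locally polyhedral. The map $X\in W^{1,2}(B_1^+;\R^n)$ is non-constant, continuous on $\overline{B_1^+}$, conformal (that is, $|X_x|=|X_y|$ and $X_x\cdot X_y=0$), and $X(I_1)\subset S$. For some open set $U\supset X(\overline{I_1})$, it minimizes the Dirichlet energy among the maps which agree with $X$ on $\Gamma_1$ and send $I_1$ into $S\cap U$.
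\end{assumption}

In suitable coordinates, the solutions of Courant's free and partially free problems satisfy this assumption near each point in the interior of the free part of the boundary. Their continuity follows from the chord-arc results quoted above. Our first main result concerns surfaces in $\R^3$.

\begin{theorem}\label{t:structure}
Let $n=3$, let $S$ be piecewise analytic, and let $X$ be as in Assumption \ref{a:main}. For every $x_0\in I_1$ there is $r>0$ such that:
\begin{itemize}
\item[(i)] each of the arcs $X((x_0-r,x_0))$ and $X((x_0,x_0+r))$ is contained in a single face or in a single edge at $X(x_0)$;
\item[(ii)] $X$ is a real analytic immersion on $\overline{B_r^+(x_0)}\setminus\{x_0\}$, its unit normal has a limit at $x_0$, and it has finite total curvature on $B_r^+(x_0)$.
\end{itemize}
\end{theorem}

Thus every compact portion of the trace consists of finitely many points and finitely many regular analytic arcs, each lying in one face or one edge. When $S$ is a polyhedron, this is a finite chain of the kind assumed by Schwarz.

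Our second main result holds in any codimension and does not need analyticity.

\begin{theorem}\label{t:tangent}
Let $S$ and $X$ be as in Assumption \ref{a:main}, and let $x_0\in I_1$. There are $\lambda,\beta>0$ and $a\in\C^n\setminus\{0\}$ with $\sum_j a_j^2=0$ such that
\[
X(x_0+z)=X(x_0)+\re(az^\lambda)+O(|z|^{\lambda+\beta})\qquad\text{as }z\to0,\ \im z\ge0\,.
\]
\end{theorem}

\begin{remark}
Analyticity cannot be replaced by smoothness in Theorem \ref{t:structure}. Let $\varphi\ge0$ be a smooth function on $\R$ vanishing exactly on a Cantor set, and let $S=\{p_2=0,\ p_3\ge-\varphi(p_1)\}$. The map $X(x+iy)=(x,y,0)$ is minimizing for the plane $\{p_2=0\}$, hence for $S$, and its trace meets the edge of $S$ in that Cantor set. We make no claim about stationary surfaces which do not minimize, nor about the analogue of Theorem \ref{t:structure} for $n\ge4$.
\end{remark}

\section{Strategy of proof and outline of the article}

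Section \ref{s:prelim} collects notation and elementary estimates. In Section \ref{s:variations} we show that Almgren's frequency function of $X$ is almost monotone.

In Section \ref{s:decay} we construct a competitor and prove Theorem \ref{t:tangent}. Deriving a differential inequality for the frequency from a competitor is the scheme of Chang \cite{Ch} and De Lellis and Spadaro \cite[Chapter 5]{DLS}. Skorobogatova, Spolaor and Stuvard \cite[Section 6]{SSS} use it with eigenfunction expansions on arcs, as we do for the high modes. Our low modes are subject to a polyhedral constraint. We move them by a projected gradient step, in the spirit of \cite{CSV}, and estimate the gain by an error bound of the type of Luo and Tseng \cite{LT}.

Theorem \ref{t:tangent} confines each half of the trace to a cusp around a ray, which may be tangent to an edge. In Section \ref{s:rays} we prove that the trace does not enter those faces along this edge which fail to be orthogonal to the tangent map, and that the convergence to the tangent map holds in $C^1$.

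In Section \ref{s:zeros} we treat the orthogonal faces. We compare $X$ with the solution of a Bj\"orling problem along the edge, so that the points where the trace leaves the edge are detected by a holomorphic function. As in \cite{DPSV}, the square of this function is real on the relevant half of the boundary. At a vertex this fails on the other half. We show, however, that the function omits a quadrant there, and that this is enough.

\section{Notation and preliminaries}\label{s:prelim}

We write $z=x+iy=re^{i\theta}$, $\partial=\frac12(\partial_x-i\partial_y)$, $\Ncal(z)=\frac1{2\pi}\log|z|$ and $\Dir(X,\Omega)=\int_\Omega|\nabla X|^2$. Full discs in $\C$ are denoted by $B_r$ and balls in $\R^n$ by $\Bbf_r(p)$. A minimizer is harmonic, and conformality reads $\partial X\cdot\partial X=0$ for the complex bilinear product.

By translating we assume that $x_0=0$ and $X(0)=0$, and we let $\Psi,\Cbf$ be as in Definition \ref{d:support} for $p=0$. After restricting to a smaller half-disc and rescaling the domain, $\sup|X|$ is as small as we wish. All competitors below are bounded by a fixed multiple of $\sup|X|$, so they take values in $U$ and in the domain of $\Psi$.

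\begin{lemma}[Hoffman \cite{Ho}]\label{l:hoffman}
Let $P\subset\R^N$ be a convex polyhedral cone and let $L$ be a linear map on $\R^N$. There is $C$ such that $\dist(p,P\cap\ker L)\le C|Lp|$ for all $p\in P$.
\end{lemma}

Apply this to the product of two of the cones forming $\Cbf$, with $L(p,q)=p-q$. We find that for all $p,q\in\Cbf$ there is a point $o$ with
\begin{equation}\label{e:chord}
[p,o]\cup[o,q]\subset\Cbf\,,\qquad |p-o|+|q-o|\le C|p-q|\,.
\end{equation}

\begin{lemma}\label{l:morrey}
There are $\alpha\in(0,\frac12)$ and $C$, depending only on $\Cbf$, such that whenever $B_R^+(x)\subset B_1^+$ and $r\le R$,
\[
\Dir(X,B_r^+(x))\le(r/R)^{2\alpha}\Dir(X,B_R^+(x))\,,\qquad
[X]^2_{C^\alpha(B^+_{R/2}(x))}\le CR^{-2\alpha}\Dir(X,B_R^+(x))\,.
\]
\end{lemma}

\begin{proof}
Let $c(\theta)=\Psi(X(x+re^{i\theta}))$, and let $o$ be given by \eqref{e:chord} for $c(0)$ and $c(\pi)$. The map $x+te^{i\theta}\mapsto\Psi^{-1}(o+\frac tr(c(\theta)-o))$ is a competitor in $B_r^+(x)$. Hence, for a.e.\ $r$,
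\[
\Dir(X,B_r^+(x))\le C\int_0^\pi|c'|^2\le Cr\frac{d}{dr}\Dir(X,B_r^+(x))\,,
\]
which gives the first inequality. Together with the interior gradient estimate for harmonic functions, it yields $|\nabla X|\le Cy^{\alpha-1}R^{-\alpha}\Dir(X,B_R^+(x))^{1/2}$ in $B^+_{3R/4}(x)$, and the second inequality follows.
\end{proof}

We will use the following interpolation several times. Let $\Omega$ be an interval ($k=1$) or a half-disc ($k=2$). If $[f]_{C^\alpha(\Omega)}\le L$ and $\sup|f|\le L(\operatorname{diam}\Omega)^\alpha$, then
\begin{equation}\label{e:interp}
\sup_\Omega|f|^{\,k+k/\alpha}\le CL^{k/\alpha}\int_\Omega|f|^k\,.
\end{equation}
Indeed, $|f|\ge\frac12\sup|f|$ within distance $(\sup|f|/2L)^{1/\alpha}$ of a maximum point.

Finally, let $Z$ be a Lipschitz vector field whose flow preserves $S$ near the trace, and let $\varphi$ be a Lipschitz function with compact support in $B_1^+\cup I_1$. Flowing $X$ for time $t\varphi$ produces a competitor $X+t\xi_t$, where $\xi_t$ is bounded in $W^{1,2}$ and converges uniformly to $\varphi Z(X)$ as $t\to0$. Minimality therefore gives
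\begin{equation}\label{e:first-var}
\int_{B_1^+}\nabla X\cdot\nabla\big(\varphi\,Z(X)\big)=0\,.
\end{equation}

\section{Variational estimates and almost-monotonicity of the frequency}\label{s:variations}

With all integrands evaluated at $re^{i\theta}$, set
\[
\Hbf(r)=\int_0^\pi|X|^2\,d\theta\,,\qquad \Ebf(r)=\int_0^\pi X\cdot r\partial_rX\,d\theta\,,\qquad
\Gbf(r)=\int_0^\pi|r\partial_rX|^2\,d\theta=\int_0^\pi|\partial_\theta X|^2\,d\theta\,,
\]
and let $\Dbf(r)=\Dir(X,B_r^+)$ and $\omega(r)=\sup_{B_r^+}|X|$. The functions $\Hbf$ and $\Dbf$ are locally absolutely continuous, with $r\Hbf'=2\Ebf$ and $r\Dbf'=2\Gbf$. They are positive, since a conformal harmonic map which is constant on an arc is constant. The frequency function $\Ibf=\Dbf/\Hbf$ satisfies
\begin{equation}\label{e:I'}
r(\log\Ibf)'=2\Big(\frac\Gbf\Dbf-\frac\Ebf\Hbf\Big)\,.
\end{equation}
Errors will be measured by
\[
\Ecal(r):=r(\Dbf^\gamma)'(r)=2\gamma\,\Dbf^\gamma\,\frac\Gbf\Dbf\,,\qquad \gamma:=\frac{\alpha}{2+2\alpha}\,.
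\]
By Lemma \ref{l:morrey}, with $\beta_0:=2\alpha\gamma$,
\begin{equation}\label{e:error}
\int_0^r\Ecal(t)\,\frac{dt}t=\Dbf(r)^\gamma\le Cr^{\beta_0}\,.
\end{equation}
In this section and the next, constants in estimates for $X$ may depend on $X$.

\begin{proposition}\label{p:variations}
The limit $\lambda=\lim_{r\downarrow0}\Ibf(r)$ exists and lies in $(0,\infty)$. For a.e.\ small $r$,
\begin{equation}\label{e:variations}
\Ibf\ge\lambda-Cr^{\beta_0}\,,\qquad \Big|\frac\Ebf\Hbf-\Ibf\Big|\le C\Ecal\,,\qquad \omega\le C\Ecal\,.
\end{equation}
\end{proposition}

\begin{proof}
Apply \eqref{e:interp} to the difference between $X$ and its mean on $B_r^+$. The Poincar\'e inequality and $X(0)=0$ give $\omega\le C\Dbf^\gamma$, so $\omega\,\Gbf/\Dbf\le C\Ecal$.

The flow of $Z=(D\Psi)^{-1}\Psi$ preserves $S$, and $Z-\mathrm{id}$ vanishes at $0$ and has Lipschitz constant at most $Ct$ on $\Bbf_t$. Letting $\varphi$ approximate the indicator function of $B_r^+$ in \eqref{e:first-var}, we obtain
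\begin{equation}\label{e:outer}
|\Dbf-\Ebf|\le C\omega\,\big(\Dbf+\sqrt{\Gbf\Hbf}\big)\,.
\end{equation}
Since $\Ebf\le\sqrt{\Gbf\Hbf}$, it follows that $\Dbf\le(1+C\omega)\sqrt{\Gbf\Hbf}$. Hence
\begin{equation}\label{e:chain}
\frac\Ebf\Hbf\le\sqrt{\frac\Gbf\Hbf}\le(1+C\omega)\frac\Gbf\Dbf\,,\qquad \Ibf\le2\sqrt{\frac\Gbf\Hbf}\le4\,\frac\Gbf\Dbf\,.
\end{equation}
By \eqref{e:I'}, $r(\log\Ibf)'\ge-C\Ecal$, so $\log\Ibf+C\Dbf^\gamma$ is non-decreasing. This gives a limit $\lambda\in[0,\infty)$ and the first estimate in \eqref{e:variations}. The second follows from \eqref{e:outer} and \eqref{e:chain}. It implies
\begin{equation}\label{e:H'}
r(\log\Hbf)'=2\Ibf+O(\Ecal)\,,
\end{equation}
whence $\log\Hbf(r)/\log r\to2\lambda$. As $\Hbf(r)\le Cr^{2\alpha}$, we get $\lambda\ge\alpha$. Now \eqref{e:chain} bounds $\Gbf/\Dbf$ from below, and the third estimate follows.
\end{proof}

\section{The competitor and uniqueness of the tangent map}\label{s:decay}

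The decay of the frequency rests on the following epiperimetric inequality. It holds for every $\lambda$ and requires no closeness to a homogeneous solution.

\begin{proposition}\label{p:epi}
For each $\lambda>0$ there are $\kappa\in(0,1)$ and $C$, depending on $\lambda$ and $\Cbf$, with the following property. If $c\in W^{1,2}((0,\pi);\R^n)$ and $c(0),c(\pi)\in\Cbf$, then there is $v\in W^{1,2}(B_1^+;\R^n)$ with $v(e^{i\theta})=c(\theta)$, $v(I_1)\subset\Cbf$, $|v|\le C\sup|c|$, and
\begin{equation}\label{e:epi}
\Dir(v,B_1^+)\le\frac{1-\kappa}{2\lambda}\int_0^\pi|c'|^2+\frac{(1+\kappa)\lambda}2\int_0^\pi|c|^2\,.
\end{equation}
\end{proposition}

We postpone its proof and first deduce Theorem \ref{t:tangent}.

\subsection{Frequency decay and proof of Theorem \ref{t:tangent}}

Apply Proposition \ref{p:epi} to $c(\theta)=\Psi(X(re^{i\theta}))$, with $\lambda$ as in Proposition \ref{p:variations}, and compare $X$ with $\Psi^{-1}(v(\cdot/r))$. This gives
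\[
\Dbf\le(1+C\omega)\Big(\frac{1-\kappa}{2\lambda}\,\Gbf+\frac{(1+\kappa)\lambda}2\,\Hbf\Big)\,.
\]
With $\lambda^*:=\frac{1+\kappa}{1-\kappa}\lambda$, we infer that $\Gbf/\Dbf\ge\lambda+\lambda^*-\lambda\lambda^*/\Ibf-C\omega$. By \eqref{e:I'} and \eqref{e:variations},
\[
r\Ibf'\ge2(\Ibf-\lambda)(\lambda^*-\Ibf)-C_1\Ecal\,.
\]
Fix $0<\beta_1<\min\{\beta_0,\lambda^*-\lambda\}$ and let $M=\Ibf-\lambda+C_1\Dbf^\gamma$. Since $\Ibf\to\lambda$ and $\Ibf\ge\lambda-Cr^{\beta_0}$, we have $rM'\ge\beta_1M-Cr^{\beta_0}$ for small $r$. Integrating $(r^{-\beta_1}M)'\ge-Cr^{\beta_0-\beta_1-1}$ from $r$ to a fixed radius, we obtain $M\le Cr^{\beta_1}$, and so
\begin{equation}\label{e:I-decay}
|\Ibf(r)-\lambda|\le Cr^{\beta_1}\,.
\end{equation}
By \eqref{e:H'} and \eqref{e:error}, $r^{-2\lambda}\Hbf(r)$ has a finite positive limit.

Set $c_r(\theta)=r^{-\lambda}X(re^{i\theta})$. Using \eqref{e:I'} and \eqref{e:variations} once more,
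\[
\frac{r^{2\lambda}}{\Hbf}\,\|r\partial_rc_r\|_{L^2}^2=\frac{\Gbf-2\lambda\Ebf+\lambda^2\Hbf}{\Hbf}=\frac r2\,\Ibf'+(\Ibf-\lambda)^2+O(\Ecal)\,.
\]
Thus $\int_{r/2}^r\|t\partial_tc_t\|_{L^2}^2\frac{dt}t\le Cr^{\beta_1}$ by \eqref{e:I-decay} and \eqref{e:error}. The Cauchy--Schwarz inequality and summation over dyadic intervals give $\|c_r-c_0\|_{L^2}\le Cr^{\beta_1/2}$ for some $c_0\ne0$.

The rescalings $X_r=r^{-\lambda}X(r\,\cdot)$ therefore converge in $L^2(B_1^+)$, at the same rate, to a non-zero $\lambda$-homogeneous map $X_0$. This map is harmonic and conformal, so $X_0=\re(az^\lambda)$ with $a\ne0$ and $a\cdot a=0$. The $X_r$ have bounded energy in $B_2^+$, hence are bounded in $C^\alpha(B_1^+)$ by Lemma \ref{l:morrey}. Finally, \eqref{e:interp} turns the rate in $L^2$ into a uniform power rate. \qed

\subsection{Construction of the competitor}

The low modes are handled by a finite-dimensional statement.

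\begin{lemma}\label{l:finite}
Let $\Qcal$ be a symmetric bilinear form on $\R^N$ and let $K\subset\R^N$ be a convex polyhedral cone. There is $C$ such that for each $c\in K$ there is $h$ with
\[
c+h\in K\,,\qquad |h|^2\le-\Qcal(c,h)\,,\qquad \Qcal(c,c)\le-C\,\Qcal(c,h)\,.
\]
\end{lemma}

\begin{proof}
Write $\Qcal(c,h)=Ac\cdot h$. Let $p$ be the point of $K$ nearest to $c-Ac$, and set $h=p-c$ and $\xi=-Ac-h$. Then $\xi$ lies in the normal cone of $K$ at $p$. In particular $\xi\cdot(c-p)\le0$, which is the second assertion.

Let $P$ be the face of $K$ containing $p$ in its relative interior, and let $P^*$ be the intersection of the polar cone of $K$ with $P^\perp$. Then $(p,\xi)\in P\times P^*$ and $|Ap+\xi|=|Ah-h|\le C|h|$. By Lemma \ref{l:hoffman} there is $(p_*,\xi_*)\in P\times P^*$ with $Ap_*=-\xi_*$ and $|p-p_*|\le C|h|$. The constant is uniform because $K$ has finitely many faces. Since $Ap_*\perp P$, we have $\Qcal(p,p)=\Qcal(p-p_*,p-p_*)\le C|h|^2$. Therefore
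\[
\Qcal(c,c)=\Qcal(p,p)-2\Qcal(c,h)-\Qcal(h,h)\le C|h|^2-2\Qcal(c,h)\le-C\,\Qcal(c,h)\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:epi}]
On $\Hcal=W^{1,2}((0,\pi);\R^n)$ consider $\Qcal(c,h)=\int_0^\pi(c'\cdot h'-\lambda^2c\cdot h)$. Inequality \eqref{e:epi} is equivalent to
\begin{equation}\label{e:epi2}
\Dir(v,B_1^+)\le\Dir(r^\lambda c,B_1^+)-\frac\kappa{2\lambda}\,\Qcal(c,c)\,.
\end{equation}
If $\Qcal(c,c)\le0$ we take $v=r^\lambda c$, so assume that $\Qcal(c,c)>0$.

Let $\Hcal_2$ be the closed span of the maps $b\sin k\theta$, with $b\in\R^n$ and $k>\lambda$ an integer. It has finite codimension in $\Hcal$, and $\Qcal$ is coercive on it. Hence $\Hcal=\Hcal_1\oplus\Hcal_2$, where the $\Qcal$-orthogonal complement $\Hcal_1$ is finite-dimensional. Write $c=c_1+c_2$ accordingly. The map $c_1$ has the same endpoint values as $c$. It is determined linearly by these values and by the sine coefficients of $c$ of order $k\le\lambda$, so $\|c_1\|_\Hcal\le C\sup|c|$.

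Among the convex cones forming $\Cbf$, choose $K_+\ni c(0)$ and $K_-\ni c(\pi)$. Apply Lemma \ref{l:finite} to $c_1$ and to
\[
K=\{g\in\Hcal_1:\ g(0)\in K_+\,,\ g(\pi)\in K_-\}\,,
\]
obtaining $h_1$, and set $h=h_1-c_2$. Then $\Qcal(c,h)=\Qcal(c_1,h_1)-\Qcal(c_2,c_2)$, and consequently
\begin{equation}\label{e:slope}
\|h\|_\Hcal^2+\Qcal(c,c)\le-C\,\Qcal(c,h)\,.
\end{equation}
Also $\|h_1\|_\Hcal\le C\|c_1\|_\Hcal$, so $\sup|h|\le C\sup|c|$. For $t\in(0,1)$ define
\[
v(re^{i\theta})=r^\lambda\big(c(\theta)+t(1-r)h(\theta)\big)\,.
\]
By the convexity of $K_\pm$, $v(I_1)\subset\Cbf$. Integrating by parts in $r$ in the mixed term, we find
\[
\Dir(v,B_1^+)\le\Dir(r^\lambda c,B_1^+)+\frac{t}{\lambda(2\lambda+1)}\,\Qcal(c,h)+Ct^2\|h\|_\Hcal^2\,.
\]
For a small $t$ depending only on $\lambda$ and $\Cbf$, \eqref{e:slope} now gives \eqref{e:epi2}.
\end{proof}

\section{Regularity along the two boundary rays}\label{s:rays}

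From now on $n=3$ and $S$ is piecewise analytic. After a rotation and a dilation of $\R^3$, the tangent map is
\[
X_0(z)=(\re z^\lambda,\im z^\lambda,0)\,.
\]
Then $e_1=X_0(1)\in\Cbf$. Near $e_1$, the cone $\Cbf$ coincides with a cone $\Tbf$ which is the union of $\R e_1$ and finitely many (possibly zero) half-planes bounded by $\R e_1$. Set
\[
\Tbf_0:=\Tbf\cap\{p_2=0\}\,.
\]
This is a line, a half-plane or a plane. In particular, it is convex.

\begin{proposition}\label{p:rays}
We have $\Tbf\subset\{p_2\le0\}$, and $\Psi(X(x))\in\Tbf_0$ for all small $x>0$. The analogous statements hold for $x<0$. Moreover, $X\in C^1(\overline{B_r^+}\setminus\{0\})$ for small $r$, and
\begin{equation}\label{e:C1}
|\nabla X(z)-\nabla X_0(z)|=o(|z|^{\lambda-1})\qquad\text{as }z\to0\,.
\end{equation}
\end{proposition}

In closed subsectors of the open half-plane, \eqref{e:C1} follows from Theorem \ref{t:tangent} and harmonicity. By the symmetry $z\mapsto-\bar z$, it is then enough to work near the positive real axis.

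\subsection{The local model}

Fix $R$ large and then $\sigma>0$ small, and for small $r$ define
\[
Y(z)=\frac{X\big((r+r\sigma z)^{1/\lambda}\big)-re_1}{r\sigma}\,,\qquad \Phi(q)=\frac{\Psi(re_1+r\sigma q)-re_1}{r\sigma}\,,\qquad A(z)=(x,y,0)\,.
\]
Then $Y$ is a conformal minimizer on $B_2^+$, for a support which agrees with $\Phi^{-1}(\Tbf)$ in $\Bbf_R$. Here $R$ depends only on $\Tbf$ and is chosen so that all competitors below take values in $\Bbf_R$. By Theorem \ref{t:tangent},
\begin{equation}\label{e:delta}
\|Y-A\|_{L^\infty(B_2^+)}+\|\Phi-\mathrm{id}\|_{C^{1,1}(\Bbf_R)}\le\delta\,,
\end{equation}
where $\delta\to0$ as $r\to0$. The results of Section \ref{s:prelim} apply to $Y$, with $\Tbf$ in place of $\Cbf$. In the rest of this section $\alpha$ and all constants depend only on $\Tbf$, and $\delta$ is small.

We first claim that, for $B_{2\rho}^+(x)\subset B_2^+$,
\begin{equation}\label{e:cacc}
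\Dir(Y,B_\rho^+(x))\le Cm^2\,,\qquad m:=\osc_{B^+_{2\rho}(x)}Y\,.
\end{equation}
Let $q=\Phi(Y(x))$. Either $q$ is within distance $Cm$ of a point $o\in\R e_1$, or $\Tbf\cap\Bbf_{4m}(q)$ is a flat disc, in which case we put $o=q$. In both cases $Z=(D\Phi)^{-1}(\Phi-o)$ is admissible in \eqref{e:first-var} on $B^+_{2\rho}(x)$. There it satisfies $|Z(Y)|\le Cm$ and $\nabla Y\cdot\nabla(Z(Y))\ge\frac12|\nabla Y|^2$. Testing with the square of a cutoff function gives \eqref{e:cacc}.

Next we show that $\Tbf\subset\{p_2\le0\}$. Let $p\in\Tbf$ and $t>0$. Take smooth functions $\varphi,\chi$ with values in $[0,1]$ and compact support in $B_1^+\cup I_1$, with $\chi=1$ on the support of $\varphi$. Write $\Phi(Y)=A+W$. The map $A+t\varphi p+(1-\chi)W$ sends $I_1$ into $\Tbf$, so its composition with $\Phi^{-1}$ is a competitor. As $r\to0$, $W\to0$ uniformly, and weakly in $W^{1,2}(B_1^+)$ by \eqref{e:cacc}. Minimality thus gives, with all integrals taken over $B_1^+$,
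\[
\int|\nabla A|^2+\int|\nabla W|^2\le\int|\nabla(A+t\varphi p)|^2+\int(1-\chi)^2|\nabla W|^2+o(1)\,.
\]
Letting $r\to0$ and then $t\to0$, we get $-p_2\int_{I_1}\varphi\ge0$, as required. Since $\Tbf$ has finitely many half-planes, it follows that
\begin{equation}\label{e:strict}
p_2\le-c\dist(p,\Tbf_0)\qquad\text{for all }p\in\Tbf\,.
\end{equation}

Fix a point of $I_1$, which we translate to the origin; the corresponding translation along $e_1$ preserves $\Tbf$. For $\rho\le1$ define
\[
d(x)=\dist\big(\Phi(Y(x)),\Tbf_0\big)\,,\qquad \mathbf a(\rho)=\frac1\rho\osc_{B_\rho^+}(Y-A)\,,\qquad \mathbf b(\rho)=\frac1{\rho^2}\int_{I_\rho}d\,.
\]
The main estimate of this section says that $\mathbf b$ decays as long as $\mathbf a$ is small.

\begin{lemma}\label{l:excursions}
Let $\mu=\frac\alpha{1+\alpha}$. There is $\eps_0>0$ such that, if $\rho\le\frac14$ and $\delta,\mathbf a(4\rho),\mathbf b(\rho)\le\eps_0$, then
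\[
\sup_{I_\rho}d\le C\rho\,\mathbf b(\rho)^\mu\,,\qquad \mathbf b(\rho/4)\le\tfrac18\,\mathbf b(\rho)+C\delta\rho\,.
\]
\end{lemma}

Granting the lemma for the moment, we complete the proof of the proposition.

\subsection{Proof of Proposition \ref{p:rays}}

Suppose that, for some $s\in(0,\frac18]$,
\begin{equation}\label{e:induction}
\mathbf a(\rho)\le\eps_0\qquad\text{for all }\rho\in[s,1]\,.
\end{equation}
By \eqref{e:delta} this holds for $s=\frac18$, and moreover $d\le C\delta$. Iterating Lemma \ref{l:excursions} along the radii $\rho_j=4^{-j}\ge s/4$, $j\ge1$, we get $\mathbf b(\rho_j)\le C\delta\rho_j$. Hence
\begin{equation}\label{e:d-decay}
\sup_{I_\rho}d\le C\delta^\mu\rho^{1+\mu}\qquad\text{for all }\rho\in[s,1]\,.
\end{equation}

Let $Z=(D\Phi)^{-1}e_1$, and let $\tau_1,\tau_2$ be the unit vectors in the directions of $Z(Y(0))$ and $\nabla\Phi_2(Y(0))$. They are orthogonal. With $\tau_3=\tau_1\times\tau_2$ we have $|\tau_j-e_j|\le C\delta$. Set $f_j=\tau_j\cdot(Y-Y(0))$, and extend $f_1$ evenly and $f_2$ oddly to $B_1$. The distributions $\Delta f_1,\Delta f_2$ are supported on the real axis. We claim that
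\begin{equation}\label{e:distribution}
|\langle\Delta f_j,\varphi\rangle|\le C\delta^\mu\rho^{1+\mu}\,,\qquad j=1,2\,,
\end{equation}
whenever $\rho\in[s,1]$, $\varphi\in C_c^\infty(B_{\rho/2})$ and $|\varphi|+\rho|\nabla\varphi|\le1$.

Indeed, $|Y-Y(0)|\le C\rho$ on $B_\rho^+$, and $\Dir(Y,B^+_{\rho/2})\le C\rho^2$ by \eqref{e:cacc}. The field $Z$ is admissible in \eqref{e:first-var} and is $C\delta$-Lipschitz. Replacing $Z(Y)$ by $Z(Y(0))$ in that identity therefore gives $|\int_{B_1^+}\nabla f_1\cdot\nabla\varphi|\le C\delta\rho^2$, which proves the claim for $j=1$. For $j=2$ we have $\langle\Delta f_2,\varphi\rangle=-2\int_{I_1}f_2\,\varphi_y$, with $f_2$ evaluated from above. Since $|\Phi_2(Y)|\le d$ on $I_1$, Taylor's formula gives $|f_2|\le C\sup_{I_\rho}d+C\delta\rho^2$ on $I_\rho$, and \eqref{e:d-decay} applies.

Let $g$ be either $f_1-x$ or $f_2-y$, so that $|g|\le C\delta$. Take $\chi\in C_c^\infty(B_{1/2})$ equal to $1$ on $B_{1/4}$. From $\chi g=\Ncal*\Delta(\chi g)$ we obtain
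\begin{equation}\label{e:potential}
g=\Ncal*(\chi\Delta g)+h\quad\text{in }B_{1/8}\,,\qquad \|h\|_{C^2(B_{1/8})}\le C\delta\,.
\end{equation}
Let $z\in B_s$ with $\im z\ge\vartheta s$, for a fixed $\vartheta\in(0,1)$. Split $\chi$ by a dyadic partition of unity into a piece supported in $B_{Cs}$ and pieces supported in annuli of radii $\rho\ge Cs$. Because $\Delta g$ is supported on the real axis, we may cut off $\nabla\Ncal(z-\cdot)$ near $z$. By \eqref{e:distribution}, the piece at scale $\rho$ contributes at most $C_\vartheta\delta^\mu\rho^\mu$ to $\nabla g(z)$. Summing gives $|\nabla g(z)|\le C_\vartheta\delta^\mu$. The third component is controlled by conformality:
\begin{equation}\label{e:third}
(\partial f_3)^2=-(\partial f_1)^2-(\partial f_2)^2\,.
\end{equation}
Since $(\partial x)^2+(\partial y)^2=0$, we conclude that
\begin{equation}\label{e:gradient}
|\nabla Y-\nabla A|\le C_\vartheta\delta^{\mu/2}\qquad\text{on }B_s\cap\{y\ge\vartheta s\}\,.
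\end{equation}

On the other hand, $[Y]_{C^\alpha(B_s^+)}\le Cs^{1-\alpha}$ by \eqref{e:induction}, \eqref{e:cacc} and Lemma \ref{l:morrey}. Therefore $\mathbf a(s)\le C_\vartheta\delta^{\mu/2}+C\vartheta^\alpha$. Choosing first $\vartheta$ and then $\delta$ small, independently of $s$, we get $\mathbf a(s)\le\eps_0/2$. So \eqref{e:induction} holds with $s/2$ in place of $s$, and by induction it holds for every $s>0$. Now \eqref{e:d-decay} gives $d(0)=0$. As the center was an arbitrary point of $I_1$, we have $\Phi(Y(I_1))\subset\Tbf_0$, and \eqref{e:gradient} gives $|\nabla Y-\nabla A|\le C\delta^{\mu/2}$ on $I_1\times(0,\frac1{16})$.

It remains to prove that $\nabla Y$ is continuous up to $I_1$. Let $y/2\le y'\le y<\frac1{16}$, and use \eqref{e:potential} with $s=2y$. The piece at scale $\rho$ contributes at most $C\rho^\mu y/\rho$ to $\nabla g(iy)-\nabla g(iy')$, so this difference is at most $Cy^\mu$. Hence $\partial f_1$ and $\partial f_2$ oscillate by at most $Cy^\mu$ on the segment $(0,iy]$. By \eqref{e:third} and continuity on this segment, $\partial f_3$ oscillates there by at most $Cy^{\mu/2}$. These bounds are uniform in the center, so $\nabla Y(\cdot+iy)$ converges uniformly on $I_1$ as $y\downarrow0$. Returning to $X$ and letting $r\to0$ proves the proposition. \qed

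\subsection{Proof of Lemma \ref{l:excursions}}

Rescale the domain and the target by $\rho$, so that we work on $B_4^+$ and $D\Phi$ is $\delta\rho$-Lipschitz. Write $\mathbf b=\int_{I_1}d$; we may assume that $\mathbf b>0$. By \eqref{e:cacc} and Lemma \ref{l:morrey},
\begin{equation}\label{e:apriori}
[Y]_{C^\alpha(B_1^+)}\le C\,,\qquad \Dir(Y,B_\ell^+(x))\le C\ell^{2\alpha}\quad\text{for }x\in I_1,\ \ell\le1\,.
\end{equation}
Thus \eqref{e:interp} gives $\sup_{I_1}d\le C\mathbf b^\mu$, the first assertion.

Let $L=D\Phi(Y(0))$ and $u=L^{-1}\Phi(Y)$. Let $\Pi$ be the nearest point projection onto the convex cone $L^{-1}\Tbf_0$, and set $\xi=u-\Pi u$ on $I_1$. Then $|\xi|$ is comparable to $d$ and $\xi\perp L^{-1}e_1$. Using \eqref{e:strict} and $|L-\mathrm{Id}|\le\delta$, we have
\begin{equation}\label{e:xi}
|\xi\cdot e_1|\le C\eps_0|\xi|\,,\qquad \xi\cdot e_2\le-c|\xi|\,,\qquad \osc_{B_1^+}(u-A)\le C\eps_0\,.
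\end{equation}

By Douglas' formula \cite{Do}, the energy of the harmonic extension of a map $v$ on $\partial B_1^+$ is
\[
\Dcal(v)=\iint K(\zeta,\eta)\,|v(\zeta)-v(\eta)|^2\,|d\zeta|\,|d\eta|\,,\qquad K(\zeta,\eta)=\frac{|\phi'(\zeta)|\,|\phi'(\eta)|}{2\pi\,|\phi(\zeta)-\phi(\eta)|^2}\,,
\]
where $\phi$ maps $B_1^+$ conformally onto the unit disc. For $x\in I_{3/4}$,
\begin{equation}\label{e:kernel}
K(x,\eta)\le\frac C{|x-\eta|^2}\,,\qquad \int_{\Gamma_1}K(x,\eta)\im\eta\,|d\eta|\ge c\,.
\end{equation}
The map $L^{-1}\Phi$ is $(1+C\delta\rho)$-bi-Lipschitz on balls of bounded radius about $Y(0)$. So the minimality of $Y$ gives
\begin{equation}\label{e:almost}
\Dcal(u)\le\Dcal(v)+C\delta\rho
\end{equation}
whenever $v=u$ outside $I_{3/4}$, $|v-u|\le C$ and $v(I_1)\subset L^{-1}\Tbf$.

Let $\ell=\mathbf b^{1/\alpha}$ and $t\in(\frac14,\frac12)$. Define $v=\Pi u$ on $[-t,t]$ and $v=u$ outside $[-t-2\ell,t+2\ell]$. On $[t,t+\ell]$, let $v$ run at constant speed along a path in $L^{-1}\Tbf$ from $\Pi u(t)$ to $u(t)$, of length at most $Cd(t)$; such a path exists by \eqref{e:chord}. On $[t+\ell,t+2\ell]$, let $v(x)=u(2x-t-2\ell)$. Proceed symmetrically near $-t$. We estimate the contributions of the different pairs of points to $\Dcal(v)-\Dcal(u)$.

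\emph{Both points lie in $[-t,t]$.} The contribution is non-positive, because $\Pi$ is $1$-Lipschitz.

\emph{One point lies in one of the four transition intervals $J$.} Put $d_t=d(t)+d(-t)$. The integral for $v$ over $J\times J$ is at most $C(\ell^{2\alpha}+d_t^2)$, by the trace theorem and \eqref{e:apriori}. For $x\in J$ and $\eta\notin J$ we have
\[
|v(x)-v(\eta)|\le C|x-\eta|^\alpha+Cd_t\min\{1,|x-\eta|/\ell\}\,.
\]
Since $\alpha<\frac12$, these pairs also contribute at most $C(\ell^{2\alpha}+d_t^2)$.

\emph{One point $x$ lies in $[-t,t]$, the other $\eta$ in $I_1$, with $|\eta|>t+2\ell$.} By convexity, $\xi(x)\cdot(\Pi u(\eta)-\Pi u(x))\le0$. Hence
\[
|\Pi u(x)-u(\eta)|^2-|u(x)-u(\eta)|^2\le2\,\xi(x)\cdot\xi(\eta)-|\xi(x)|^2\le Cd(\eta)^2\,.
\]
A given pair $(x,\eta)$ is of this kind for a set of $t$ of measure at most $|x-\eta|$, and only if $|x-\eta|\ge2\ell$. After averaging in $t$, the contribution is therefore at most $C|\log\ell|\int_{I_1}d^2$.

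\emph{One point $x$ lies in $[-t,t]$, the other $\eta$ in $\Gamma_1$.} By \eqref{e:xi} and $\sup d\le C\eps_0^\mu$,
\[
|\Pi u(x)-u(\eta)|^2-|u(x)-u(\eta)|^2=2\,\xi(x)\cdot(u(\eta)-u(x))+|\xi(x)|^2\le|\xi(x)|\,(-c\im\eta+C\eps_0^\mu)\,.
\]
By \eqref{e:kernel}, for small $\eps_0$ these pairs contribute at most $-c\int_{I_{1/4}}d$.

The remaining pairs contribute nothing. Averaging \eqref{e:almost} in $t$ and using $\int_{I_1}d^2\le C\mathbf b^{1+\mu}$, we arrive at
\[
\int_{I_{1/4}}d\le C|\log\mathbf b|\,\mathbf b^{1+\mu}+C\mathbf b^2+C\delta\rho\,.
\]
For small $\eps_0$, this is the second assertion. \qed

\section{Contact with an edge and proof of the main result}\label{s:zeros}

The last ingredient is a fact about holomorphic functions.

\begin{lemma}\label{l:quadrant}
Let $F\not\equiv0$ be holomorphic in $B_R^+$ and continuous on $B_R^+\cup I_R$. Suppose that $F^2$ is real on $(0,R)$, and that $F(I_R)$ does not meet one of the four open coordinate quadrants. Then $F$ has no zeros in $(0,r)$ for some $r>0$.
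\end{lemma}

We first show how it implies Theorem \ref{t:structure}.

\begin{proof}[Proof of Theorem \ref{t:structure}]
By symmetry it suffices to prove (i) for $x>0$. If $e_1$ lies in an open sector of $\Cbf$, then (i) follows from Theorem \ref{t:tangent}. Otherwise $e_1$ is the direction of an edge $E_+$. If $\Tbf_0$ is a line, then $X(x)\in E_+$ for small $x>0$ by Proposition \ref{p:rays}.

We may therefore assume that $\Tbf_0$ is two-dimensional. By Proposition \ref{p:rays} and Definition \ref{d:support}(b), for small $x>0$ the point $X(x)$ lies in $E_+$ or in one of at most two adjacent faces, and all of these are contained in one analytic surface $M_+$. Likewise, for small $x<0$ the trace meets at most one edge $E_-$, and the faces allowed by Proposition \ref{p:rays} lie in one analytic surface $M_-$. One of $E_-$, $M_-$ may be absent; if both are present, then $E_-\subset M_-$. The tangent plane of $M_\pm$ at $0$ is spanned by $X_0(\pm1)$ and $e_3$. Let $n_\pm$ be a unit normal of $M_\pm$.

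\emph{Step 1: a defining function for the edge.} By Bj\"orling's theorem there is an embedded analytic minimal surface $\Sigma$ through $0$ which contains the analytic continuation of $E_+$ and meets $M_+$ orthogonally along it. Let $f$ be the signed distance from $\Sigma$, with $\nabla f(0)=e_3$. It is analytic near $0$, and for small $x>0$,
\begin{equation}\label{e:detect}
X(x)\in E_+\quad\Longleftrightarrow\quad f(X(x))=0\,.
\end{equation}
We have $D^2f\,\nabla f=0$, and $|\Delta f|\le C|f|$ since $\Sigma$ is minimal. By \eqref{e:C1}, $X$ is an immersion in a punctured neighborhood of $0$; let $N$ be its unit normal. Then
\[
\Delta(f\circ X)=|X_x|^2\big(\Delta f-D^2f(N,N)\big)\,,\qquad |D^2f(N,N)|\le C|N\times\nabla f|=C\,\frac{|\nabla(f\circ X)|}{|X_x|}\,.
\]
Consequently,
\begin{equation}\label{e:f-eq}
|\Delta(f\circ X)|\le C|z|^{\lambda-1}|\nabla(f\circ X)|+C|z|^{2\lambda-2}|f\circ X|\,.
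\end{equation}

\emph{Step 2: removal of the terms of order zero.} Let $s_\pm(p)=p\cdot X_0(\pm1)$. The pair $(s_\pm,f)$ is a system of analytic coordinates on $M_\pm$, so on $M_\pm$ we can write
\[
\partial_{n_\pm}f=\phi_\pm(s_\pm)+f\,g_\pm
\]
with $\phi_\pm$ and $g_\pm$ analytic. By the choice of $\Sigma$, $\phi_+\equiv0$. Choose smooth functions $k_\pm$ near $0\in\R^3$ with $k_\pm=0$ and $\partial_{n_\pm}k_\pm=-g_\pm$ on $M_\pm$; if $M_-$ is absent, put $k_-=0$. Then
\begin{equation}\label{e:neumann}
\partial_{n_\pm}(e^{k_\pm}f)=\phi_\pm(s_\pm)\qquad\text{on }M_\pm\,.
\end{equation}
Let $\chi(\theta)$ be smooth, equal to $1$ near $\theta=0$ and to $0$ near $\theta=\pi$, and set
\[
k=\chi\,k_+(X)+(1-\chi)\,k_-(X)\,,\qquad w=e^k f(X)\,.
\]
Since $X$ is harmonic, $|k|+|z||\nabla k|+|z|^2|\Delta k|\le C|z|^\lambda$. Put $\nu=\min\{\lambda,\frac12\}$. By \eqref{e:f-eq} there are measurable coefficients $b$ and $q$ such that
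\begin{equation}\label{e:w-eq}
\Delta w+b\cdot\nabla w+qw=0\,,\qquad |b|\le C|z|^{\nu-1}\,,\qquad |q|\le C|z|^{\nu-2}\,.
\end{equation}

Extend $q$ and $b_1$ evenly, and $b_2$ oddly, to a small disc $B_r$, and consider the equation
\[
\psi(z)=1-\int_{B_r}\big(\Ncal(z-\zeta)-\Ncal(\zeta)\big)\,(b\cdot\nabla\psi+q\psi)(\zeta)\,d\zeta\,.
\]
We solve it among functions $\psi\in C^0(B_r)\cap C^1(B_r\setminus\{0\})$ which are even in $y$ and have $\psi(0)=1$, with the distance induced by $\sup|z|^{1-\nu}|\nabla\psi|$. Since $\int_\C|z-\zeta|^{-1}|\zeta|^{\nu-2}\,d\zeta=C|z|^{\nu-1}$, the right-hand side is a contraction with constant $Cr^\nu$. We obtain a solution $\psi$ of the equation in \eqref{e:w-eq} with
\begin{equation}\label{e:psi}
|\psi-1|+|z||\nabla\psi|\le C|z|^\nu\,,\qquad \psi_y=0\ \text{ on }I_r\setminus\{0\}\,.
\end{equation}
The quotient $v=w/\psi$ is $C^1$ up to $I_r\setminus\{0\}$ and satisfies
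\begin{equation}\label{e:v-eq}
|\Delta v|\le C|z|^{\nu-1}|\nabla v|\,,\qquad |v|+|z||\nabla v|\le C|z|^\lambda\,.
\end{equation}

\emph{Step 3: boundary conditions.} Call $x\in I_r\setminus\{0\}$ an \emph{edge point} if $X$ maps a neighborhood of $x$ in $I_r$ into $E_\pm$, and a \emph{face point} otherwise. If $X(x)$ lies in a face, then $X_y(x)$ is normal to $M_\pm$ by \eqref{e:first-var}. By continuity the same holds at every face point. Thus, by \eqref{e:neumann} and \eqref{e:psi},
\[
v_y=\psi^{-1}\,(X_y\cdot n_\pm)\,\phi_\pm(s_\pm(X))\qquad\text{at face points}\,.
\]
For $x>0$, this gives $v_y=0$ at face points, while $v_x=0$ at edge points by \eqref{e:detect}. So
\begin{equation}\label{e:right}
v_xv_y=0\qquad\text{on }(0,r)\,.
\end{equation}

Now let $x<0$ be small. Then $s_-(X)>0$, and $X_y\cdot n_-$ has a fixed sign by \eqref{e:C1}. The analytic function $\phi_-$ does not change sign on a short interval to the right of $0$. Hence $v_y$ has the same weak sign at all face points. On $E_-$ we have $k_-=0$ and $f=\phi_*(s_-)$, with $\phi_*$ analytic and $\phi_*(0)=0$. If $\phi_*\equiv0$, then $v_x=0$ at edge points. Otherwise $\phi_*(s)=cs^m(1+O(s))$, with $c\ne0$ and $m\ge1$. Then, at edge points, \eqref{e:C1} and \eqref{e:psi} give
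\[
\frac{xv_x}v=\frac{xw_x}w-\frac{x\psi_x}\psi=m\lambda+o(1)\,,
\]
so $xv_x$ has the sign of $c$. In all cases, after decreasing $r$, there are $\epsilon_1,\epsilon_2\in\{\pm1\}$ such that
\begin{equation}\label{e:left}
\text{at each point of }(-r,0)\,,\quad \epsilon_1v_x\le0\quad\text{or}\quad\epsilon_2v_y\le0\,.
\end{equation}

\emph{Step 4: proof of \textup{(i)}.} We use the classical similarity principle. Let $G=v_x-iv_y$, and set $h=\bar\partial G/G$ where $G\ne0$ and $h=0$ elsewhere. Extend $h$ to $B_r$ by $h(\bar z)=\overline{h(z)}$. By \eqref{e:v-eq}, $\bar\partial G=hG$ in $B_r^+$ and $h\in L^p(B_r)$ for some $p>2$. The Cauchy transform $\Lambda$ of $h$ is therefore continuous, solves $\bar\partial\Lambda=h$, and is real on $I_r$. Hence
\[
F(z)=z\,e^{-\Lambda(z)}\,G(z)
\]
is holomorphic in $B_r^+$. By \eqref{e:v-eq} it is continuous up to $I_r$, with $F(0)=0$. By \eqref{e:right}, it maps $(0,r)$ into the coordinate axes. Together with \eqref{e:left}, this shows that $F(I_r)$ omits an open quadrant.

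If $F\equiv0$, then $v\equiv0$. Otherwise, by Lemma \ref{l:quadrant} and after decreasing $r$, $F$ does not vanish on $(0,r)$. By connectedness it is then either real throughout or purely imaginary throughout, so $v_x$ vanishes either nowhere or everywhere on $(0,r)$. Since $v(x)\to0$ as $x\downarrow0$, the same alternative holds for $v$. By \eqref{e:detect}, the arc $X((0,r))$ either lies in $E_+$ or avoids it. In the second case it lies in a single face, again by connectedness.

\emph{Step 5: proof of \textup{(ii)}.} A conformal harmonic map which is $C^1$ up to a boundary interval continues analytically across it if it sends the interval into a regular analytic curve, or into a regular analytic surface which it meets orthogonally; see \cite{Le1,Le2} and \cite[Chapter 2]{DHT}. By (i), this applies on both sides of $0$. By \eqref{e:C1}, $X$ is an immersion on $\overline{B_r^+}\setminus\{0\}$ and $N(z)\to e_3$ as $z\to0$.

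The absolute curvature has density $\Delta\log|X_x|\ge0$. The geodesic curvature of the trace is bounded: on an edge by the curvature of the edge, and on a face by the second fundamental form of the face, because the conormal of the surface is normal to it. Thus $|\partial_y\log|X_x||\le C|X_x|\le C|x|^{\lambda-1}$ on $I_r\setminus\{0\}$. Setting $\Theta(\rho)=\int_0^\pi\log|X_x(\rho e^{i\theta})|\,d\theta$, the divergence theorem gives
\[
\int_{B_r^+\setminus B_\rho^+}\Delta\log|X_x|\le C-\rho\,\Theta'(\rho)\,.
\]
By \eqref{e:C1}, $\Theta(\rho)=\pi(\lambda-1)\log\rho+O(1)$. So $\rho\,\Theta'(\rho)$ is bounded along a sequence $\rho\downarrow0$, and the total curvature is finite.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:quadrant}]
We may assume that $F$ is not constant. By Schwarz reflection, $F^2$ is holomorphic across $(0,R)$, so the zeros of $F$ there are isolated. Also, $F$ cannot vanish on an interval. We can thus fix $r\in(0,R)$ with $F(r)\ne0$ and $F(-r)\ne0$, and it suffices to show that $F$ has finitely many zeros in $(0,r)$.

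Choose an open ray $L$ from the origin, inside the omitted quadrant, which contains no critical value of $F$ and whose line does not contain $F(\Gamma_r)$. Then
\[
P=\{z\in\Gamma_r:\ F(z)\in L\}
\]
is finite. Indeed, it stays away from $\pm r$, and it is contained in the zero set of a non-trivial real analytic function on the open semicircle.

Let $x_j\in(0,r)$ be a zero of $F^2$ of order $m_j\ge1$. Near $x_j$ we have $F=c_j\zeta^{m_j/2}$, where $c_j^2$ is real and $\zeta$ is a conformal coordinate which vanishes at $x_j$ and preserves the upper half-plane. As we pass above $x_j$ from right to left, $\arg F$ increases by $m_j\pi/2$. Between consecutive zeros, $\arg F$ is constant and is a multiple of $\pi/2$. Over any four consecutive zeros it therefore increases by at least $2\pi$, so an arc of $F^{-1}(L)$ issues into $B_r^+$ from at least one of them.

Continue such an arc to a connected component of $F^{-1}(L)\cap B_r^+$. Since $L$ contains no critical value, this is a smooth curve, properly embedded in $B_r^+\setminus\{F=0\}$, along which $|F|$ strictly increases. Its forward limit points lie in $\partial B_r^+$ and are mapped into $L$. As $F(I_R)\cap L=\emptyset$, they belong to $P$. Near a point of $P$, $F$ is a local diffeomorphism, so only one such curve can arrive there with $|F|$ increasing. Curves issuing from different zeros are distinct. Hence $F$ has at most $4\,\#P+3$ zeros in $(0,r)$.
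\end{proof}

\end{document}
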